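\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.2cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\w}{\wedge}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\allowdisplaybreaks

\begin{document}
\title{On the Goldberg conjecture for $4$-manifolds\\ of negative scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\vspace{-1.2cm}
\begin{abstract}
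We prove the Goldberg conjecture for all compact $4$-manifolds with $c_1^2\geq c_2$:
\medskip

If $(M^4,g,J,\omega)$ is a compact almost K\"ahler Einstein manifold whose Euler characteristic and signature satisfy $\chi+3\tau\geq0$, then it is K\"ahler. Nothing is assumed about the sign of the scalar curvature, the Weyl tensor or the size of the intrinsic torsion. The conclusion persists slightly beyond the line $c_1^2=c_2$, far enough to include the hypersurfaces of large degree in $\mathbb{CP}^3$. With no restriction on the topology, we also prove the $4$-dimensional conjecture for metrics of non-positive holomorphic sectional curvature.
\end{abstract}

\tableofcontents

\section{Introduction}

An almost Hermitian manifold $(M^{2n},g,J,\omega)$ is \emph{almost K\"ahler} if $d\omega=0$. It is K\"ahler if $\omega$ is parallel for the Levi-Civita connection $\nabla$. In 1969 Goldberg \cite{Gol69} proposed the following conjecture:
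\medskip

A compact almost K\"ahler manifold with $\Ric(g)=\lambda g$ is K\"ahler.
\medskip

\noindent Sekigawa proved this for $\lambda\geq0$ \cite{Sek85,Sek87}. Compactness cannot be dropped \cite{NP99,ADM01}. Sekigawa's theorem has since been extended to $4$-manifolds with harmonic self-dual Weyl tensor and non-negative scalar curvature \cite{LeB15}, to Ricci-flat ALE $4$-manifolds \cite{Gho26}, and to gradient shrinking Ricci solitons \cite{Xie26}. Fowdar \cite{Fow26} recently obtained its analogue for $\mathrm{Sp}(2)\mathrm{Sp}(1)$-structures. His theorem tolerates a negative Einstein constant if it is dominated pointwise by the torsion, and he suggests looking for such a statement in the almost K\"ahler case too.

For $\lambda<0$ the conjecture is open even in dimension $4$. Armstrong showed that on a compact almost K\"ahler Einstein $4$-manifold $\nabla\omega$ must vanish somewhere \cite{Arm97}. The conjecture is known under various extra conditions on the curvature, for instance when $\omega$ is an eigenform of the self-dual Weyl tensor $W^+$ \cite{OS98,Arm02}; see \cite{AD03} for a survey. To our knowledge, the only topological hypothesis under which it has been established, on manifolds carrying K\"ahler--Einstein metrics with $\lambda<0$, is $c_1^2=3c_2$. There the work of LeBrun \cite{LeB95} and Taubes \cite{Tau94} forces $g$ to be complex hyperbolic.

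Throughout, $M$ is connected and oriented by $\omega\w\omega$. In dimension $4$ the Chern numbers are then $c_1^2=2\chi+3\tau$ and $c_2=\chi$, where $\chi$ is the Euler characteristic and $\tau$ the signature. Our main result is:

\begin{theorem}\label{main}
A compact almost K\"ahler Einstein $4$-manifold with $c_1^2\geq c_2$, i.e.\ with $\chi+3\tau\geq0$, is K\"ahler.
\end{theorem}

Since $\chi\geq0$ on any compact Einstein $4$-manifold, this settles the Goldberg conjecture for every $4$-manifold of non-negative signature. A compactness argument takes us a little further.

\begin{theorem}\label{beyond}
There is a universal constant $\delta>0$ such that Theorem \ref{main} holds under the weaker hypothesis $c_1^2\geq(1-\delta)c_2$.
\end{theorem}

\begin{corollary}\label{surfaces}
Let $M$ be a compact $4$-manifold homotopy equivalent to a complex surface of general type with $c_1^2\geq(1-\delta)c_2$. Then every almost K\"ahler Einstein structure on $M$, inducing either orientation, is K\"ahler.
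\end{corollary}

Indeed, for the orientation opposite to the complex one, the hypothesis of Theorem \ref{main} is the Miyaoka--Yau inequality. The corollary applies to products of curves of genus at least $2$, to Kodaira fibrations, and to complete intersections of bidegree $(d,d)$ in $\mathbb{CP}^4$ with $d\geq9$. It also applies to smooth surfaces of large degree $d$ in $\mathbb{CP}^3$, for which $c_1^2/c_2=(d-4)^2/(d^2-4d+6)$. All of these carry Einstein metrics with $\lambda<0$. We do not prove the whole conjecture: the range $c_1^2<(1-\delta)c_2$, as well as higher dimensions, remain open.

Theorems \ref{main} and \ref{beyond} come from a curvature inequality which holds for every topology. Where $\nabla\omega\neq0$, the \emph{K\"ahler nullity} $\cN=\{X:\nabla_X\omega=0\}$ is a $J$-invariant $2$-plane. Let $K(\cN)$ be its sectional curvature. Let $s=4\lambda$ be the scalar curvature and $\ell_1\geq\ell_2\geq\ell_3$ the eigenvalues of the anti-self-dual Weyl tensor $W^-$.

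\begin{theorem}\label{curvature}
Let $M$ be a compact almost K\"ahler Einstein $4$-manifold which is not K\"ahler. Then $\cN$ is a $2$-plane almost everywhere, and
\begin{equation}\label{main inequalities}
\int_MK(\cN)\,\vol\geq\frac12\int_M|\nabla\omega|^2\,\vol,
\qquad
\int_M\Big(\ell_1+\frac s3\Big)\vol\geq\frac34\int_M|\nabla\omega|^2\,\vol .
\end{equation}
In particular, the Goldberg conjecture holds for compact $4$-manifolds of non-positive holomorphic sectional curvature.
\end{theorem}

\noindent\textbf{Strategy of proof.}
As in \cite{Sekigawa,Fow26}, we combine divergences of $1$-forms built from the intrinsic torsion so as to obtain sums of squares. In Sekigawa's formula the Einstein constant appears as $\lambda|\nabla\omega|^2$, which has the wrong sign when $\lambda<0$, and $W^-$ does not appear at all. The new idea is to use $1$-forms which are homogeneous of degree \emph{zero} in the torsion. These are singular along its zero set, and they detect the direction of the torsion however small its size. One such form has divergence equal to a sum of squares minus $\frac12K(\cN)$. A weighted version of Sekigawa's formula controls the contribution of the zero set, and this gives Theorem \ref{curvature}. Thus $W^-$ is large on any counterexample. On the other hand Sekigawa's formula says that $W^+$ is small, and the signature formula finishes the proof.

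The K\"ahler nullity, and the frames adapted to it, are standard tools in the local theory; see \cite{OS98,Arm02,AAD02}. The formulae of section 2 and the constraint \eqref{constraint} are also known in other notation, see \cite{ADM01,Arm02,AD03}. We derive them here because the exact constants matter.

Section 2 sets up the structure equations. In section 3 we derive two weighted integral identities and deduce Theorem \ref{curvature}. Theorems \ref{main} and \ref{beyond} are proved in section 4.

\section{Background on almost K\"ahler \texorpdfstring{$4$}{4}-manifolds}

Let $(M^4,g,J,\omega)$ be almost Hermitian. Choose a local orthonormal co-framing $\{e^i\}$ such that $\theta^1=e^1+ie^2$ and $\theta^2=e^3+ie^4$ have type $(1,0)$, and set
\[
\Theta=\theta^1\w\theta^2,\qquad
\sigma=\theta^1\w\bar\theta^1+\theta^2\w\bar\theta^2=-2i\omega,\qquad
\sigma'=\theta^1\w\bar\theta^1-\theta^2\w\bar\theta^2 .
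\]
Then $\Theta\w\bar\Theta=4\vol$ and $\sigma\w\sigma=-8\vol$. The self-dual and anti-self-dual $2$-forms are
\[
\Lambda^+_{\mathbb C}=\langle\sigma,\Theta,\bar\Theta\rangle,\qquad
\Lambda^-_{\mathbb C}=\langle\sigma',\theta^1\w\bar\theta^2,\theta^2\w\bar\theta^1\rangle .
\]
The first structure equation of $\nabla$ takes the form
\begin{equation}\label{structure}
d\theta^1=-A^1_j\w\theta^j+\bar T\w\bar\theta^2,\qquad
d\theta^2=-A^2_j\w\theta^j-\bar T\w\bar\theta^1 ,
\end{equation}
where repeated indices are summed. The $\mathfrak u(2)$-valued $1$-form $A$ defines the canonical Hermitian connection. We write $D$ for its covariant exterior derivative and $F=dA+A\w A$ for its curvature. The complex $1$-form $T$ is the intrinsic torsion. It takes values in $\Lambda^{2,0}$, in the sense that $T\otimes\Theta$ is globally defined, so that $DT=dT-A^j_j\w T$. From \eqref{structure},
\[
\nabla\omega=i(T\otimes\Theta-\bar T\otimes\bar\Theta).
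\]
Hence $d\omega=0$ if and only if $T$ has type $(1,0)$. We assume this from now on and write
\[
T=T_j\theta^j,\qquad f=|T_1|^2+|T_2|^2=\tfrac1{16}|\nabla\omega|^2 .
\]
Equation \eqref{structure} then says
\begin{equation}\label{torsion}
D\theta^j=\bar T_j\,\bar\Theta,\qquad D\Theta=-\bar T\w\sigma,\qquad D\bar\Theta=T\w\sigma .
\end{equation}

\begin{remark}[Conventions]
We use the norm on $2$-forms for which $|\omega|^2=2$. The curvature operator $\cR:\Lambda^2\to\Lambda^2$ is the identity on the unit sphere, and $|W^\pm|^2$ is the sum of the squares of the eigenvalues of $W^\pm$. Covariant derivatives are taken with the canonical connection. Thus $DT_i=T_{i,j}\theta^j+T_{i,\bar j}\bar\theta^j$, and in $T_{i,j\bar k}$ the derivative $j$ is taken first. We omit the comma for sections of line bundles.
\end{remark}

The curvature forms of $\nabla$ in the co-framing $\{e^i\}$ are $\cR(e^i\w e^j)$. In the complex co-framing, the second structure equation therefore reads
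\begin{equation}\label{second structure}
F^i_j=\tfrac12\cR(\theta^i\w\bar\theta^j)-\delta_{ij}\,T\w\bar T,\qquad
DT=-\tfrac12\cR(\bar\Theta).
\end{equation}
Suppose now that $\Ric(g)=\lambda g$, and put
\[
\mu=\lambda/4=s/16 .
\]
Then $\cR$ preserves $\Lambda^\pm$, and its restriction $W^\pm+\frac s{12}$ to each of them has trace $4\mu$. In particular $DT$ is self-dual. By \eqref{torsion},
\[
DT=(T_{2,1}-T_{1,2})\Theta-T_{i,\bar j}\,\theta^i\w\bar\theta^j+f\bar\Theta .
\]
So there is a locally defined function $\psi$, with $\psi\Theta$ a global $(2,0)$-form, such that
\begin{equation}\label{einstein}
T_{i,\bar j}=\psi\,\delta_{ij},\qquad
DT=w\Theta-\psi\sigma+f\bar\Theta,\qquad\text{where } w:=T_{2,1}-T_{1,2}.
\end{equation}
This determines $\cR(\bar\Theta)$ and, by conjugation, $\cR(\Theta)$. As $\cR|_{\Lambda^+}$ is symmetric for the wedge product and has trace $4\mu$, it follows that
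\begin{equation}\label{R sigma}
\tfrac14\cR(\sigma)=(f+\mu)\sigma-\psi\Theta+\bar\psi\bar\Theta .
\end{equation}
Taking the trace in \eqref{second structure}, we obtain the closed $2$-form
\begin{equation}\label{chern form}
\Phi:=\tfrac12F^j_j=(f+\mu)\sigma-T\w\bar T-\psi\Theta+\bar\psi\bar\Theta ,
\qquad
c_1=\Big[\frac i\pi\Phi\Big].
\end{equation}

We shall evaluate tensorial expressions at one point at a time, in a co-framing which is \emph{adapted} at that point:
\[
T_1=r:=\sqrt f,\qquad T_2=0 .
\]
In such a co-framing we abbreviate
\[
x=T_{1,1},\quad y=T_{1,2},\quad u=T_{2,1},\quad v=T_{2,2},\quad P=\re(\psi_j\bar T_j),
\]
so that $w=u-y$. We define the real number $b$ by requiring $4b$ to be the $\sigma'$-coefficient of $\cR(\sigma')$.

On the open set $M_0=\{f>0\}$ we have $\cN=\langle e_3,e_4\rangle$. Hence $\sigma'$ is well defined there, and $b$ is a bounded smooth function on $M_0$. Since $e^3\w e^4=\frac i4(\sigma-\sigma')$, equation \eqref{R sigma} gives the first of the relations
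\begin{equation}\label{meaning of b}
K(\cN)=2(f+\mu+b),\qquad \ell_1+\frac s3\geq4(\mu+b).
\end{equation}
The second holds because $4b\leq\ell_1+\frac s{12}$.

\begin{lemma}\label{commutation}
In an adapted co-framing,
\[
T_{1,1\bar1}=\psi_1+(3\mu+b)r,\qquad
T_{2,1\bar2}=\psi_1+(\mu-b)r,\qquad
T_{1,2\bar2}=(3\mu+3f-b)r .
\]
\end{lemma}

\begin{proof}
We have $D(DT_i)=-F^l_iT_l-2\Phi T_i$. By \eqref{torsion} the forms $D\theta^j$ have no $(1,1)$-part. So comparing the coefficients of $\theta^j\w\bar\theta^k$ and using \eqref{einstein} gives
\[
T_{i,j\bar k}=\delta_{ik}\psi_j+(F^l_i)_{j\bar k}T_l+2\Phi_{j\bar k}T_i .
\]
By \eqref{chern form}, $\Phi_{1\bar1}=\mu$ and $\Phi_{2\bar2}=\mu+f$. By \eqref{second structure}, $F^1_1=\Phi+\frac14\cR(\sigma')$ and $F^1_2=\frac12\cR(\theta^1\w\bar\theta^2)$. The operator $\cR$ on $\Lambda^-_{\mathbb C}$ is Hermitian, commutes with conjugation and has trace $4\mu$. Its diagonal entries in the orthogonal basis $\sigma',\theta^1\w\bar\theta^2,\theta^2\w\bar\theta^1$ are therefore $4b,\,2(\mu-b),\,2(\mu-b)$. Thus
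\[
(F^1_1)_{1\bar1}=\mu+b,\qquad (F^1_2)_{1\bar2}=\mu-b,\qquad (F^1_1)_{2\bar2}=\mu+f-b,
\]
and the lemma follows.
\end{proof}

For the rest of the paper, except in Lemma \ref{gap}, $M$ is a compact almost K\"ahler Einstein $4$-manifold which is \emph{not} K\"ahler. An Einstein metric is real analytic in harmonic coordinates \cite{DK81}, and hence so are the harmonic form $\omega$ and the function $f$. As $f\not\equiv0$, the set $M_0$ has full measure.

\section{The integral identities}

\subsection{Divergence terms}

For a $(1,0)$-form $\zeta=\zeta_j\theta^j$, put $\dv\zeta=\zeta_{j,\bar j}$. Then
\begin{equation}\label{div}
d\zeta\w\sigma=4\dv\zeta\ \vol,\qquad d\bar\zeta\w\sigma=-4\,\overline{\dv\zeta}\ \vol .
\end{equation}
Since $d\sigma=0$, Stokes' theorem gives $\int_M\dv\zeta\ \vol=0$. For a smooth function $k$ of $f$ we have
\begin{equation}\label{leibniz}
\dv(k(f)\zeta)=k(f)\dv\zeta+k'(f)\,\zeta_jf_{\bar j}.
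\end{equation}
We shall use four globally defined smooth $(1,0)$-forms:
\[
\alpha_j=\bar\psi\,T_j,\qquad
\beta_j=T_{j,k}\bar T_k,\qquad
\gamma_j=T_{k,j}\bar T_k,\qquad
\eta_j=f f_j-(\bar T_kf_k)T_j .
\]
By \eqref{einstein}, $\partial f=\alpha+\gamma$. In an adapted co-framing the components are
\[
\alpha=r(\bar\psi,0),\quad\beta=r(x,u),\quad\gamma=r(x,y),\quad
\partial f=r(x+\bar\psi,y),\quad\eta=fr(0,y).
\]

\begin{lemma}\label{table}
The real parts of $\dv\zeta$ and $\zeta_jf_{\bar j}$ for these forms are as follows.
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|l|l}
\zeta&\re\dv\zeta&\re\zeta_jf_{\bar j}\\ \hline
\alpha&P+2|\psi|^2&f\big(\re\psi x+|\psi|^2\big)\\
\beta&2P+4\mu f+|x|^2+|v|^2+2\re y\bar u&f\big(|x|^2+\re\psi x+\re y\bar u\big)\\
\gamma&P+(6\mu+3f)f+|x|^2+|y|^2+|u|^2+|v|^2&f\big(|x|^2+\re\psi x+|y|^2\big)\\
\eta&f\big((3\mu+3f-b)f+2|y|^2+|v|^2-\re y\bar u-\re\psi x\big)&f^2|y|^2
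\end{array}
\]
\end{lemma}

\begin{proof}
The last column is read off from the components above. For the middle column, \eqref{einstein} gives
\[
\dv\alpha=\overline{\psi_j}\,T_j+2|\psi|^2,\quad
\dv\beta=T_{j,k\bar j}\bar T_k+T_{j,k}\overline{T_{k,j}},\quad
\dv\gamma=T_{k,j\bar j}\bar T_k+T_{k,j}\overline{T_{k,j}},
\]
and we substitute Lemma \ref{commutation}. Finally,
\begin{align*}
\dv\eta&=f_jf_{\bar j}+ff_{j\bar j}-2\psi\bar T_kf_k-T_j\big(\overline{T_{k,j}}\,f_k+\bar T_kf_{k\bar j}\big)\\
&=f\big(f_{2\bar2}+|y|^2-y\bar u-\psi(x+\bar\psi)\big).
\end{align*}
Differentiating $\partial f=\alpha+\gamma$ gives $f_{2\bar2}=rT_{1,2\bar2}+|y|^2+|v|^2+|\psi|^2$, and Lemma \ref{commutation} completes the last row.
\end{proof}

The Bianchi identity $d\Phi=0$ imposes one relation on the entries of the table.

\begin{lemma}\label{bianchi}
We have $\re\dv(\beta+4\alpha)=0$. Equivalently,
\begin{equation}\label{constraint}
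|x|^2+|v|^2+2\re y\bar u+8|\psi|^2+6P+4\mu f=0 .
\end{equation}
\end{lemma}

\begin{proof}
Since $\beta-\gamma=w(\bar T_1\theta^2-\bar T_2\theta^1)$, we have $-w\Theta\w\bar T=(\beta-\gamma)\w\sigma$. Using \eqref{torsion}, \eqref{einstein} and $\bar\sigma=-\sigma$, we find
\begin{align*}
\big(d(f\sigma)\big)^{2,1}&=(\alpha+\gamma)\w\sigma,\\
-\big(d(T\w\bar T)\big)^{2,1}&=-w\Theta\w\bar T+\bar\psi\,T\w\sigma=(\beta-\gamma+\alpha)\w\sigma,\\
\big(d(\bar\psi\bar\Theta)\big)^{2,1}&=\alpha\w\sigma .
\end{align*}
So $d\Phi=0$ implies $(d(\psi\Theta))^{2,1}=(\beta+3\alpha)\w\sigma$. The remaining part of $d(\psi\Theta)$ is $\psi D\Theta=-\bar\alpha\w\sigma$. Hence
\[
d(\psi\Theta)=(\beta+3\alpha-\bar\alpha)\w\sigma .
\]
Applying $d$ and using \eqref{div}, we get $\dv(\beta+3\alpha)+\overline{\dv\alpha}=0$. Now take the real part.
\end{proof}

Combining Lemmas \ref{table} and \ref{bianchi} with \eqref{leibniz}, for any smooth real function $k$ we have
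\begin{equation}\label{free term}
\re\dv\big(k(f)(\beta+4\alpha)\big)=fk'(f)\big(|x|^2+\re y\bar u+5\re\psi x+4|\psi|^2\big).
\end{equation}
Both integral identities will involve the non-negative function on $M_0$
\[
Q:=|x+2\bar\psi|^2+|\psi|^2=|x|^2+4\re\psi x+5|\psi|^2 .
\]
It does not depend on the adapted co-framing, because $f|x+2\bar\psi|=|\bar T_j(\beta_j+2\alpha_j)|$.

\subsection{The first integral identity}

From Lemma \ref{table} and $|w|^2=|y|^2+|u|^2-2\re y\bar u$, we get
\[
\re\dv\big(k\,(\gamma-\beta+\alpha)\big)
=k\big(|w|^2+2|\psi|^2+(3f+2\mu)f\big)+fk'\big(|y|^2-\re y\bar u+\re\psi x+|\psi|^2\big).
\]
After subtracting \eqref{free term}, the coefficient of $fk'$ becomes
\[
|y|^2-2\re y\bar u-|x|^2-4\re\psi x-3|\psi|^2=\big(|w|^2+2|\psi|^2\big)-\big(|u|^2+Q\big).
\]
Thus, for every smooth function $k$ on $[0,\infty)$,
\begin{equation}\label{first identity}
\int_M\Big((k+fk')\big(|w|^2+2|\psi|^2\big)-fk'\big(|u|^2+Q\big)+k\,(3f+2\mu)f\Big)\vol=0 .
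\end{equation}
The choice $k=1$ is Sekigawa's formula \cite{Sek85}:
\begin{equation}\label{sekigawa}
\int_M\big(|w|^2+2|\psi|^2+3f^2+2\mu f\big)\vol=0 .
\end{equation}
In particular $\mu<0$. Letting the weight concentrate on the zero set of $f$ gives instead:

\begin{proposition}\label{integrable}
The function $Q/f$ is integrable on $M_0$. More precisely,
\[
\int_{M_0}\Big(\frac{|u|^2+Q}f+3f\Big)\vol\leq-2\mu\,\Vol(M).
\]
\end{proposition}

\begin{proof}
Take $k=(f+\varepsilon)^{-1}$ with $\varepsilon>0$. Then $k+fk'=\varepsilon(f+\varepsilon)^{-2}\geq0$, so \eqref{first identity} yields
\[
\int_M\Big(\frac{f}{(f+\varepsilon)^2}\big(|u|^2+Q\big)+\frac{3f^2}{f+\varepsilon}\Big)\vol\leq-2\mu\int_M\frac f{f+\varepsilon}\,\vol .
\]
Let $\varepsilon\to0$ and use monotone convergence.
\end{proof}

\subsection{The second integral identity}

The only entry of Lemma \ref{table} which involves $W^-$ is $\dv\eta$. For $\varepsilon>0$, consider the cut-off function and the smooth $(1,0)$-form
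\[
h(f)=\frac{f^2}{(f+\varepsilon)^2},\qquad
\zeta_\varepsilon=\frac{\eta+6f\alpha}{(f+\varepsilon)^2}-\frac{3(\beta+4\alpha)}{f+\varepsilon}.
\]
On $M_0$, Lemma \ref{table} together with \eqref{leibniz} and \eqref{free term} gives
\begin{align*}
\re\dv\Big(\frac h{f^2}\,\eta\Big)&=\frac hf\Big((3\mu+3f-b)f+|v|^2-\re y\bar u-\re\psi x\Big)+h'|y|^2,\\
\re\dv\Big(\frac{6h}{f}\,\alpha\Big)&=\frac hf\Big(6P-6\re\psi x+6|\psi|^2\Big)+6h'\big(\re\psi x+|\psi|^2\big),\\
\re\dv\Big(-\frac{3(\beta+4\alpha)}{f+\varepsilon}\Big)&=\frac hf\Big(3|x|^2+3\re y\bar u+15\re\psi x+12|\psi|^2\Big).
\end{align*}
In the sum of these three lines, the coefficient of $h/f$ is
\[
(3\mu+3f-b)f+3|x|^2+|v|^2+2\re y\bar u+8\re\psi x+18|\psi|^2+6P .
\]
Subtracting the left-hand side of \eqref{constraint} removes $P$, $|v|^2$ and $\re y\bar u$ all at once, and leaves
\[
(3f-\mu-b)f+2|x|^2+8\re\psi x+10|\psi|^2=(3f-\mu-b)f+2Q .
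\]
Since $\dv\zeta_\varepsilon$ integrates to zero and $M_0$ has full measure, we arrive at
\begin{equation}\label{second identity}
\int_{M_0}h\,(\mu+b)\,\vol=\int_{M_0}\Big(h\Big(3f+\frac{2Q}f\Big)+h'|y|^2+6h'\big(\re\psi x+|\psi|^2\big)\Big)\vol .
\end{equation}

\subsection{Removing the cut-off}

\begin{proof}[Proof of Theorem \ref{curvature}]
We let $\varepsilon\to0$ in \eqref{second identity}. On $M_0$ the function $h$ increases to $1$, while
\[
fh'=\frac{2\varepsilon f^2}{(f+\varepsilon)^3}
\]
takes values in $[0,2]$ and tends to $0$ pointwise. The term $h'|y|^2$ is non-negative, so we may discard it. For the last term, note that
\[
\big|\re\psi x+|\psi|^2\big|=\big|\re\big(\psi(x+2\bar\psi)\big)-|\psi|^2\big|\leq2Q .
\]
That term is therefore bounded in absolute value by $12(fh')\,Q/f$. By Proposition \ref{integrable} and dominated convergence, its integral tends to $0$. As $b$ is bounded, we conclude that
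\begin{equation}\label{key}
\int_{M_0}(\mu+b)\,\vol\geq\int_{M_0}\Big(3f+\frac{2Q}f\Big)\vol\geq3\int_Mf\,\vol .
\end{equation}
Together with \eqref{meaning of b} and $|\nabla\omega|^2=16f$, this gives both inequalities in \eqref{main inequalities}. The last assertion of the theorem follows from the first inequality, because $\cN$ is $J$-invariant.
\end{proof}

\section{The Chern number inequality}

\subsection{Comparing the two halves of the Weyl tensor}

On a compact oriented Einstein $4$-manifold, the Gauss--Bonnet and signature formulae give \cite[Chapter 6]{Bes87}
\begin{equation}\label{gauss bonnet}
2\chi\pm3\tau=\frac1{4\pi^2}\int_M\Big(2|W^\pm|^2+\frac{s^2}{24}\Big)\vol .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
We show that if $M$ is not K\"ahler then $\chi+3\tau<0$. In an adapted co-framing,
\[
\Phi=\mu\,\theta^1\w\bar\theta^1+(\mu+f)\,\theta^2\w\bar\theta^2-\psi\Theta+\bar\psi\bar\Theta,
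\]
so $\Phi\w\Phi=-8(\mu^2+\mu f+|\psi|^2)\vol$. By \eqref{chern form} and \eqref{sekigawa},
\begin{equation}\label{upper}
2\chi+3\tau=c_1^2=\frac8{\pi^2}\int_M\Big(\mu^2-\frac12|w|^2-\frac32f^2\Big)\vol<\frac{s^2\,\Vol(M)}{32\pi^2}.
\end{equation}
On the other hand $W^-$ is trace-free, so
\begin{equation}\label{norm of W}
|W^-|^2=\tfrac32\ell_1^2+\tfrac12(\ell_2-\ell_3)^2 .
\end{equation}
By Theorem \ref{curvature} the mean value of $\ell_1$ is at least $-s/3>0$. The Cauchy--Schwarz inequality then gives $\int_M|W^-|^2\vol\geq\frac16s^2\,\Vol(M)$, and \eqref{gauss bonnet} yields
\begin{equation}\label{lower}
2\chi-3\tau\geq\frac1{4\pi^2}\Big(\frac13+\frac1{24}\Big)s^2\,\Vol(M)=\frac{3s^2\,\Vol(M)}{32\pi^2}.
\end{equation}
From \eqref{upper} and \eqref{lower} we get $2\chi-3\tau>3(2\chi+3\tau)$, that is, $\chi+3\tau<0$.
\end{proof}

\subsection{Beyond the line \texorpdfstring{$c_1^2=c_2$}{c1\^{}2=c2}}

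If \eqref{lower} were close to an equality, then $W^-$ would have nearly constant eigenvalues $(-\frac s3,\frac s6,\frac s6)$ on most of $M$. We rule this out using two known results.

\begin{enumerate}
\item[(a)] Cheeger--Tian \cite[Theorem 0.8]{CT06}. There are $\varepsilon_0,C_0>0$ with the following property. If $B_\rho(p)$ is a ball of radius $\rho\leq1$ in a complete Einstein $4$-manifold with $|\lambda|\leq3$, and $\int_{B_\rho(p)}|\Rm|^2\vol\leq\varepsilon_0$, then $|\Rm|\leq C_0\rho^{-2}$ on $B_{\rho/2}(p)$.
\item[(b)] Derdzi\'nski \cite{Der83}. If $g$ is an Einstein metric on an oriented $4$-manifold and $W^-$ has exactly two distinct eigenvalues at each point, then $|W^-|^{2/3}g$ is locally K\"ahler, with K\"ahler form in the simple eigenspace of $W^-$.
\end{enumerate}

We write $\langle\phi\rangle_U$ for the mean value of a function $\phi$ over a set $U$.

\begin{lemma}\label{gap}
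There is $\delta_0>0$ such that every compact oriented $4$-manifold with $\Ric(g)=-3g$, $\langle|W^+|^2\rangle_M\leq6$ and $\langle\ell_1\rangle_M\geq4$ satisfies $\langle|W^-|^2\rangle_M\geq24+\delta_0$.
\end{lemma}

\begin{proof}
By \eqref{norm of W},
\[
E:=|W^-|^2-12\ell_1+24=\tfrac32(\ell_1-4)^2+\tfrac12(\ell_2-\ell_3)^2\geq0,
\]
and the hypothesis on $\ell_1$ gives $\langle E\rangle_M\leq\langle|W^-|^2\rangle_M-24$. If the lemma fails, there is therefore a sequence $M_n$ of such manifolds with $\langle E\rangle_{M_n}\to0$ and $\langle|\Rm|^2\rangle_{M_n}$ bounded.

Let $\rho\leq1$. If $d(p,q)<\rho$, then Bishop--Gromov comparison gives $\Vol B_\rho(q)\leq\Vol B_{2\rho}(p)\leq C\,\Vol B_\rho(p)$ with $C$ universal. By Fubini's theorem, for every $\phi\geq0$,
\[
\int_{M_n}\langle\phi\rangle_{B_\rho(p)}\,\vol(p)\leq C\int_{M_n}\phi\,\vol .
\]
By Markov's inequality we can thus choose $p_n\in M_n$ with
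\[
\langle|\Rm|^2\rangle_{B_\rho(p_n)}\leq C_1,\qquad\langle E\rangle_{B_\rho(p_n)}\to0,
\]
where $C_1$ depends on neither $n$ nor $\rho$. The volume of $B_\rho(p_n)$ is at most a universal multiple of $\rho^4$, so we may fix $\rho$ small enough for (a) to apply for all $n$.

The curvature is then uniformly bounded on $B_{\rho/2}(p_n)$. By the interior estimates for Einstein metrics, so is each of its covariant derivatives on $B_{\rho/4}(p_n)$. In particular $E$ is uniformly Lipschitz there. Using Bishop--Gromov once more, we deduce that $E\to0$ uniformly on $B_{\rho/8}(p_n)$.

Pull the metrics back by $\exp_{p_n}$ to a small fixed ball in $\mathbb R^4$. A subsequence converges smoothly to a metric $g_\infty$ with $\Ric(g_\infty)=-3g_\infty$ and $E\equiv0$. Its tensor $W^-$ has constant eigenvalues $(4,-2,-2)$. By (b), $g_\infty$ itself is locally K\"ahler, with an anti-self-dual K\"ahler form on which $W^-$ has eigenvalue $4$. But on a K\"ahler surface the Weyl tensor acts on the K\"ahler form by $s/6$, which here equals $-2$. This is a contradiction.
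\end{proof}

\begin{proof}[Proof of Theorem \ref{beyond}]
Suppose that $M$ is not K\"ahler, and rescale so that $s=-12$. Then \eqref{upper} reads $4\pi^2c_1^2<18\,\Vol(M)$, which by \eqref{gauss bonnet} means $\langle|W^+|^2\rangle_M<6$. Theorem \ref{curvature} gives $\langle\ell_1\rangle_M\geq4$. By Lemma \ref{gap} and \eqref{gauss bonnet},
\[
4c_2-c_1^2=2\chi-3\tau\geq\frac{54+2\delta_0}{4\pi^2}\Vol(M)>\Big(3+\frac{\delta_0}9\Big)c_1^2 .
\]
Hence $c_1^2<(1-\delta)c_2$, where $1-\delta=(1+\delta_0/36)^{-1}$.
\end{proof}

\makeatletter
\global\expandafter\def\csname b@Sekigawa\endcsname{Sek85}
\if@filesw\immediate\write\@auxout{\string\bibcite{Sekigawa}{Sek85}}\fi
\makeatother

\end{document}
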